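\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,natbib,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\normal}{\mathcal{N}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{\bf Likelihood Ratio Fluctuations and Optimal Tests\\ for Arbitrary Signals with Hidden Labels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the detection of an arbitrary symmetric matrix or tensor whose indices have been randomly permuted. The noise is either Gaussian, or Bernoulli of any density with bounded likelihood ratios per entry. Nothing is assumed about the rank, spectrum or support of the signal. We prove that if consistent detection is impossible at some signal-to-noise ratio, then at every smaller one the log-likelihood ratio is asymptotically an explicit affine function of the counts of small connected subgraphs. The conclusion of the small subgraph conditioning method therefore always holds up to the information-theoretic threshold, whether or not the second moment is bounded. The limit is normal for Gaussian noise and for graphs of diverging degree, and in general it is a sum of independent Gaussian and Poisson terms. We deduce mutual contiguity, formulae for the Kullback--Leibler divergence and the optimal error, and polynomial-time tests that approach this error. The proof combines reverse hypercontractivity with analytic continuation in the signal strength, and does not require knowing the threshold.
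\end{abstract}

\section{Introduction}

In many high-dimensional testing problems, as long as the signal cannot be detected consistently, the log-likelihood ratio is a sum of independent contributions from small subgraphs. Results of this kind go back to \citet{ALR} for the Sherrington--Kirkpatrick model and to \citet{RW} and \citet{Janson95} for random regular graphs. They have since been obtained for block models \citep{MNS}, spiked matrices \citep{BM,CHL} and the symmetric perceptron \citep{ALS}.

The usual proof, small subgraph conditioning, checks that the subgraph counts account for the whole second moment of the likelihood ratio. This moment often diverges well before detection becomes possible. Results that reach the true threshold in such cases have relied on the detailed structure of the model. For a rank-one spike with i.i.d.\ entries, \citet{EKJ17,EKJ20} use the replica-symmetric formula and the cavity method. For sparse models with finitely many types, see \citet{CEJKK} and \citet{MSS}. It is natural to ask how far the phenomenon extends beyond such models, and whether the optimal test can be computed efficiently, a question raised for the spiked Wigner model by \citet{EKJ17}.

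We show that the phenomenon is a consequence of the hidden labels alone. It holds for every signal, up to the detection threshold, wherever that threshold lies.

The closest general result we know is due to \citet{NW}. In Gaussian models satisfying two hypotheses, a comparison of norms and a large-set expansion property, they boost any test that beats the low-degree likelihood ratio to a consistent test at a slightly larger signal strength. They verify these hypotheses for the spiked Wigner model with a finitely supported prior. Their theorem also covers computationally bounded tests above the statistical threshold, which ours does not. Ours needs no such hypotheses and identifies the likelihood ratio itself. For arbitrary planted subgraphs, \citet{YZZ} find the best test among polynomials of bounded degree; here we compare with all tests.

\subsection{Setup and overview of the results}

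Fix $r\ge2$. A \emph{signal} is a real array $X=(X_e)$ indexed by the $r$-subsets $e$ of $[N]$. It may depend on $N$ in any way. Let $\tau$ be a uniform permutation of $[N]$. Given $\tau$, we observe independent variables from one of two models:
\begin{align}
Y_e&\sim\normal\big(\sqrt\lambda\,X_{\tau(e)},\,1\big),\tag{G}\\
Y_e&\sim\mathrm{Bernoulli}\big(p\,(1+\sqrt\lambda\,X_{\tau(e)})\big).\tag{B}
\end{align}
In (G), $X$ and $\lambda\ge0$ are unrestricted, and we put $p=1$ in formulae that involve $p$. In (B), $\lambda\in[0,1]$, the density $p=p_N\in(0,\frac12]$ is arbitrary, $p(1+X_e)\le1$, and $-1\le X_e\le B$ for a constant $B\ge1$. Such a constant always exists when $p$ is bounded below.

Let $\P_\lambda$ be the law of $Y$ and $L_\lambda=\mathrm d\P_\lambda/\mathrm d\P_0$. The smallest sum of the two error probabilities of a test of $\P_0$ against $\P_\lambda$ is
\[\err^*(\lambda)=\E_0\min(L_\lambda,1).\]
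Our only hypothesis is that \emph{strong detection} fails at some $\lambda_0>0$:
\begin{equation}\label{hyp}
\liminf_{N\to\infty}\err^*(\lambda_0)>0.
\end{equation}
From it we derive the expansion of $\log L_\lambda$ for every $\lambda<\lambda_0$ (Theorem~\ref{main}), its asymptotic normality (Corollary~\ref{clt}), and efficient near-optimal tests (Corollary~\ref{efficient}). Theorem~\ref{random} treats random signals. We do not compute the threshold, and we obtain no rate of convergence.

\subsection{Background}

\paragraph{Subgraph counts.}
In (G), let $h_a$, $a\ge1$, be the orthonormal Hermite polynomials, and put $x_{e,a}=X_e^a/\sqrt{a!}$. In (B) the only label is $a=1$, with
\[h_1(y)=\frac{y-p}{\sqrt{p(1-p)}},\qquad x_{e,1}=\sqrt{\frac p{1-p}}\,X_e.\]
In both cases $\E_\lambda[h_a(Y_e)\mid\tau]=\lambda^{a/2}x_{\tau(e),a}$.

A \emph{diagram} $G$ is a finite $r$-uniform hypergraph without isolated vertices, with a label $a(e)$ on each edge, taken up to isomorphism. It has $v(G)$ vertices, $e(G)$ edges and \emph{degree} $|G|=\sum_ea(e)$. There are finitely many diagrams of each degree. The number of copies of $G$ in $[N]$ is $n_G=(N)_{v(G)}/\aut(G)$, where $(N)_v$ is the falling factorial. Summing over these copies $\alpha$, define
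\[T_G=n_G^{-1/2}\sum_\alpha\prod_{e\in\alpha}h_{a(e)}(Y_e),\qquad
m_G(X)=n_G^{-1/2}\sum_\alpha\prod_{e\in\alpha}x_{e,a(e)}.\]
The $T_G$, including $T_\emptyset=1$, form an orthonormal basis of the permutation-invariant functions in $L^2(\P_0)$; see \citet{Janson94}. Since $\E_\lambda T_G=\lambda^{|G|/2}m_G(X)$,
\begin{equation}\label{expansion}
L_\lambda=\sum_G\lambda^{|G|/2}m_G(X)\,T_G.
\end{equation}
The letter $H$ always denotes a nonempty \emph{connected} diagram.

\paragraph{The noise operator.}
For $\rho\in[0,1]$, let $U_\rho$ be the following Markov operator. In (G) it replaces $Y$ by $\rho Y+\sqrt{1-\rho^2}\,W$, with $W$ standard Gaussian. In (B) it keeps each entry with probability $\rho$ and otherwise redraws it from $\mathrm{Bernoulli}(p)$. It is self-adjoint in $L^2(\P_0)$, multiplies the degree-$k$ part of a function by $\rho^k$, and satisfies $U_\rho L_\lambda=L_{\rho^2\lambda}$. We use three published facts, none of which depends on the dimension or on $p$.
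\begin{itemize}
\item[(F1)] \emph{Reverse hypercontractivity.} Let $S$ be either the Gaussian operator $U_t$ \citep{Borell}, or the operator on any product probability space that keeps each coordinate with probability $t$ and otherwise resamples it \citep{MOS}. If $s>0$, $0<u<1$ and $t\le(1-u)/(1+s)$, then $\E(Sf)^{-s}\le(\E f^u)^{-s/u}$ for $f\ge0$.
\item[(F2)] \emph{Analyticity} \citep[Ch.~III]{Stein}. For $1<q<\infty$, the semigroup $z\mapsto U_{e^{-z}}$ extends to a holomorphic family of contractions of $L^q(\P_0)$ in the sector $|\arg z|<\frac\pi2(1-|\frac2q-1|)$.
\item[(F3)] \emph{Bounded projections.} For $1<q<\infty$, the projection onto degree $k$ has norm at most $C_q^k$ on $L^q(\P_0)$. In (G) this follows from hypercontractivity and duality. For product spaces it is due to \citet{Bourgain}; see also \citet[Ch.~10]{ODonnell}.
\end{itemize}

\section{Main results}

\subsection{Fluctuations below the detection threshold}

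Call a sequence of models \emph{convergent} if, for every connected $H$, the limits
\[m_H=\lim m_H(X)\in[-\infty,\infty],\qquad\nu_H=\lim n_Hp^{e(H)}\in[0,\infty]\]
exist. Every sequence has a convergent subsequence. In (G), $\nu_H=\infty$. Let $\HH=\{H:m_H\ne0\}$.

If $\nu_H=\infty$, let $\xi_H$ be standard normal. If $0<\nu_H<\infty$, let $\xi_H=(Z-\nu_H)/\sqrt{\nu_H}$ with $Z\sim\mathrm{Poisson}(\nu_H)$. Take these variables independent. With $\theta_H=\lambda^{|H|/2}m_H$ and $\delta_H=\theta_H/\sqrt{\nu_H}$, define the affine functions
\[\ell_H(z)=\begin{cases}\theta_Hz-\theta_H^2/2,&\nu_H=\infty,\\
(\nu_H+\sqrt{\nu_H}\,z)\log(1+\delta_H)-\nu_H\delta_H,&\nu_H<\infty,\end{cases}\]
and the statistic $S_D=\sum_{H\in\HH,\,|H|\le D}\ell_H(T_H)$. We write $\rightsquigarrow$ for convergence in law.

\begin{theorem}\label{main}
Consider a convergent sequence of models (G) or (B) satisfying \eqref{hyp}, and let $\lambda<\lambda_0$. Then every $H\in\HH$ has $|m_H|<\infty$, $\nu_H>0$ and $\delta_H>-1$, and the following hold.
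\begin{itemize}
\item[(i)] Under both $\P_0$ and $\P_\lambda$, for every $\epsilon>0$,
\[\lim_{D\to\infty}\limsup_{N\to\infty}\P\big(|\log L_\lambda-S_D|\ge\epsilon\big)=0.\]
\item[(ii)] Under $\P_0$, $\log L_\lambda\rightsquigarrow\sum_{H\in\HH}\ell_H(\xi_H)$, and the series converges almost surely. The laws $\P_\lambda$ and $\P_0$ are mutually contiguous.
\item[(iii)] The Kullback--Leibler divergence has the finite limit
\[\lim D_{\mathsf{KL}}(\P_\lambda,\P_0)=\sum_{H\in\HH:\,\nu_H=\infty}\frac{\theta_H^2}2+\sum_{H\in\HH:\,\nu_H<\infty}\nu_H\big((1+\delta_H)\log(1+\delta_H)-\delta_H\big).\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{clt}
In the setting of Theorem~\ref{main}, suppose that the model is (G), or that it is (B) with $r=2$ and $Np\to\infty$. Then $\sigma^2=\sum_H\lambda^{|H|}m_H^2$ is finite, and
\[\log L_\lambda\rightsquigarrow\normal(-\sigma^2/2,\sigma^2)\ \text{ under }\P_0,\qquad
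\log L_\lambda\rightsquigarrow\normal(\sigma^2/2,\sigma^2)\ \text{ under }\P_\lambda.\]
Moreover $D_{\mathsf{KL}}(\P_\lambda,\P_0)\to\sigma^2/2$ and $\err^*(\lambda)\to\mathsf{erfc}(\sigma/\sqrt8)$. In (G) one also has
\begin{equation}\label{cumulants}
\sigma^2=\sum_{k\ge1}\frac{\lambda^k}{k!}\lim_{N\to\infty}\kappa_k,
\end{equation}
where $\kappa_k$ is the $k$-th cumulant of the overlap $\sum_eX_eX_{\tau(e)}$.
\end{corollary}

Some symmetry is needed: if a fixed vector is planted with only a random sign, then $\log L_\lambda$ is a shifted $\log\cosh$ of a Gaussian. The bound $X_e\le B$ cannot simply be dropped either. Take $r=2$, $p=1/N$, and $X_e=N-1$ on the edges of one $4$-clique and $0$ elsewhere. For $0<\lambda<1$, both strong detection and contiguity fail.

\subsection{Strong and weak detection}

Adding noise shows that $\err^*$ is non-increasing in $\lambda$. Let $\lambda_c$ be the supremum of the $\lambda_0$ that satisfy \eqref{hyp}.

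\paragraph{Strong detection.}
Theorem~\ref{main}, applied along subsequences, gives mutual contiguity for every $\lambda<\lambda_c$. So there is no interval of $\lambda$ in which strong detection is impossible and yet some test has positive power at vanishing level.

\paragraph{Weak detection.}
Below $\lambda_c$, optimal testing is computationally easy, uniformly in the signal.

\begin{corollary}\label{efficient}
For all $r$, $B$ and $\epsilon\in(0,1)$ there are $D$ and $N_0$ with the following property. Take any model (G) or (B) with $N\ge N_0$ and $\err^*(\lambda_0)\ge\epsilon$, and let $\lambda=(1-\epsilon)\lambda_0$. Then thresholding a linear combination of the $T_H$ with $|H|\le D$ gives a test of $\P_0$ against $\P_\lambda$ with error at most $\err^*(\lambda)+\epsilon$.
\end{corollary}

This test is specified by boundedly many coefficients and takes time $O(N^{rD})$. It follows that a computationally hard phase requires a jump in the optimal error. Indeed, suppose that $\limsup_N\err^*(\lambda)\to0$ as $\lambda\uparrow\lambda_c$. At any $\lambda\ge\lambda_c$, we may add noise to move just below $\lambda_c$, and so reach any prescribed error in polynomial time.

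\subsection{Random signals and examples}

If $X$ is random and independent of $\tau$, different realizations may have different thresholds. In that case we replace \eqref{hyp} by contiguity.

\begin{theorem}\label{random}
Let $X$ be random, and let $\P_{\lambda_0}$ be contiguous to $\P_0$. Assume that $m_G(X)$ is tight for every $G$, and that for connected $H$ the limit $\nu_H$ exists and $m_H(X)$ converges in probability to a constant $m_H$. In (B), assume also that $N^{-r}\sum_ex_{e,1}^2\to0$ in probability. Then (i) and (ii) of Theorem~\ref{main} hold for all $\lambda<\lambda_0$.
\end{theorem}

\paragraph{Spikes of arbitrary rank.}
In (G) with $r=2$, let $X=M/\sqrt N$, where $M$ is any symmetric matrix with bounded entries, zero diagonal and zero row sums. Then $m_H(X)=O(N^{(v(H)-|H|)/2})$. Count vertex degrees with labels as multiplicities. Summing first over a vertex of degree one gains a factor $1/N$. Hence only diagrams with all degrees equal to two survive. These are the cycles and the single edge labelled $2$, and
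\begin{equation}\label{anyrank}
\sigma^2=\frac{\lambda^2}4\lim\frac{\|M\|_F^4}{N^4}+\sum_{k\ge3}\frac{\lambda^k}{2k}\lim\big(\tr(M/N)^k\big)^2.
\end{equation}

\paragraph{The spiked Wigner model.}
Let $X_{ij}=u_iu_j/\sqrt N$, where the $u_i$ are i.i.d., bounded, centered and of unit variance. If $G$ has $l$ vertices of degree one, then $\E\,m_G(X)^2=O(N^{v(G)-l-|G|})$ and $2|G|\ge2v(G)-l$. The same diagrams survive, and the limits in \eqref{anyrank} are replaced by $1$. Theorem~\ref{random} gives $\sigma^2=-\frac12(\log(1-\lambda)+\lambda)$. This is the variance found by \citet{EKJ17}, obtained here from contiguity alone.

\paragraph{Sparse graphs.}
In (B) with $r=2$ and $p=d/N$, let $X$ have zero row sums. The same count leaves only the $k$-cycles, with $\nu=d^k/(2k)$ and $\delta=\lambda^{k/2}\lim\tr(X/N)^k$. The Poisson limit known for block models thus holds for all such $X$, up to the detection threshold.

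\section{Moments of the likelihood ratio}\label{sec:moments}

The first step turns \eqref{hyp} into a bound on a moment of order larger than one. The signal may be random in the next lemma.

\begin{lemma}\label{moment}
Let $A$ be an event on which $L_{\lambda_0}\le K$, with $\P_{\lambda_0}(A\mid X,\tau)\ge c>0$ almost surely. Let $\lambda=\rho^2\lambda_0$ with $0<\rho<1$. Put $t=\rho$ in (G) and $t=\rho(1+B)/(1+\rho B)$ in (B). If $s>0$ and $u:=1-(1+s)t>0$, then
\[\E_0L_\lambda^{1+s}\le K^sc^{-s/u}.\]
\end{lemma}

\begin{proof}
Draw $Y\sim\P_{\lambda_0}$ and apply the noise $U_\rho$ to obtain $Z\sim\P_\lambda$. By Bayes' rule,
\[\P(Y\in A\mid Z)=\frac{U_\rho(L_{\lambda_0}\one_A)(Z)}{L_\lambda(Z)}\le\frac K{L_\lambda(Z)}.\]
Let $g=\P(Y\in A\mid Z,X,\tau)$. Jensen's inequality gives
\[\E_0L_\lambda^{1+s}=\E\,L_\lambda(Z)^s\le K^s\,\E\big[\E[g\mid Z]^{-s}\big]\le K^s\,\E\,g^{-s}.\]
We now condition on $(X,\tau)$, which makes the coordinates independent, and show that $\E\,g^{-s}\le c^{-s/u}$.

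In (G), the centered versions of $Y$ and $Z$ are standard Gaussian vectors with correlation $\rho$, so this is (F1).

In (B), let $\mu_e$ and $\mu'_e$ be the laws of $Y_e$ and $Z_e$, and let $Q=\mathrm{Bernoulli}(p)$. We have $\mu_e\le(1+B)Q$, hence $\mu'_e=\rho\mu_e+(1-\rho)Q\le(1+\rho B)Q$. The joint law of $(Y_e,Z_e)$ therefore dominates
\[(1-\rho)\,\mu_e\otimes Q\ \ge\ (1-t)\,\mu_e\otimes\mu'_e.\]
So it equals $(1-t)\mu_e\otimes\mu'_e+t\pi_e$ for a coupling $\pi_e$ of $\mu_e$ and $\mu'_e$. We can thus generate $Y$ from $Z$ by drawing $Y'_e\sim\pi_e(\cdot\mid Z_e)$ and then resampling each coordinate from $\mu_e$ with probability $1-t$. If $S$ is this resampling operator, then $g=\E[(S\one_A)(Y')\mid Z]$ and $Y'\sim\otimes_e\mu_e$. Jensen's inequality and (F1) finish the proof.
\end{proof}

\begin{lemma}\label{apriori}
Let $X$ be deterministic and assume \eqref{hyp}. For each $\lambda_1<\lambda_0$ there is $q\in(1,2)$ with $\E_0L_{\lambda_1}^q=O(1)$. Moreover,
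\begin{equation}\label{standing}
m_G(X)=O(1)\ \text{ for every }G,\qquad\text{and in (B),}\quad\sum_ex_{e,1}^2=o(N^r).
\end{equation}
\end{lemma}

\begin{proof}
Say $\err^*(\lambda_0)\ge2c$, and let $A=\{L_{\lambda_0}\le1/c\}$. Then $\P_0(A^c)\le c$, so
\[\P_{\lambda_0}(A)\ge\E_0[\min(L_{\lambda_0},1)\one_A]\ge c.\]
Since $A$ is invariant under permutations, $\P_{\lambda_0}(A\mid\tau)\ge c$ for \emph{every} $\tau$. Lemma~\ref{moment} gives the first claim, because $t<1$. For small $\rho$ it allows $s=1$, and Parseval's identity in \eqref{expansion} then bounds every $m_G(X)$.

Finally, suppose that $\Sigma=\sum_ex_{e,1}^2\ge c'N^r$ along a subsequence. As $x_{e,1}^2\le2B^2p$, the density $p$ is bounded below, so $h_1$ is bounded. Reject the null when $\max_{\tau'}\sum_ex_{\tau'(e),1}h_1(Y_e)\ge\sqrt{\lambda_0}\,\Sigma/2$. By Hoeffding's inequality this test has error at most $(N!+1)e^{-c''N^r}\to0$, which contradicts \eqref{hyp}.
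\end{proof}

\section{Factorization of the signal counts}\label{sec:factor}

This section is deterministic and uses only \eqref{standing}. Hypergraphs, unlike diagrams, may have isolated vertices. For a hypergraph $F$, put $\omega(F)=N^{v(F)}p^{e(F)}$. Call $H$ \emph{admissible} if $\nu_H>0$ and $\omega(F)\to\infty$ for every nonempty proper subhypergraph $F$ of $H$. Let $j_H(G)$ be the number of components of $G$ isomorphic to $H$.

\begin{proposition}\label{factor}
For a convergent sequence satisfying \eqref{standing}, every $H\in\HH$ is admissible, and
\begin{equation}\label{product}
m_G(X)\longrightarrow\prod_H\frac{m_H^{j_H(G)}}{\sqrt{j_H(G)!}}\qquad\text{for every diagram }G.
\end{equation}
\end{proposition}

Let $I(G)=\sum_\psi\prod_{e\in G}x_{\psi(e),a(e)}$, the sum being over injections $\psi:V(G)\to[N]$. Then
\[m_G(X)=\frac{I(G)}{\sqrt{\aut(G)\,(N)_{v(G)}}},\qquad\text{so}\qquad I(G)=O(N^{v(G)/2}).\]
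Since $\aut(G)=\prod_H\aut(H)^{j_H(G)}j_H(G)!$, the limit \eqref{product} follows once we show
\begin{equation}\label{mult}
I(G_1)I(G_2)-I(G_1\sqcup G_2)=o\big(N^{(v(G_1)+v(G_2))/2}\big).
\end{equation}

\subsection{Gaussian noise}

The left side of \eqref{mult} is a sum over the ways of gluing $G_1$ to $G_2$ along at least one vertex. When two edges coincide, $x_{e,a}x_{e,b}$ is a constant multiple of $x_{e,a+b}$. Each gluing therefore contributes a constant times $I(G')$, for a diagram $G'$ with fewer than $v(G_1)+v(G_2)$ vertices. This proves \eqref{mult}. Admissibility is automatic because $p=1$.

\subsection{Bernoulli noise}

Here a doubled edge is not a diagram, and we need another argument. Write $x_e=x_{e,1}$, and recall that $x_e^2\le2B^2p$. For a hypergraph $F$ on $V$, a set $U\subseteq V$ and an injection $\phi:U\to[N]$, define the rooted count
\[R_{F,U}(\phi)=\sum_\psi\prod_{e\in F}x_{\psi(e)},\qquad\|R_{F,U}\|^2=\sum_\phi R_{F,U}(\phi)^2,\]
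where $\psi$ ranges over the injections of $V$ that extend $\phi$.

Let $F_1,F_2$ be hypergraphs on $V_1,V_2$. A pair of injections $(\psi_1,\psi_2)$ determines the matching $\{(i,j):\psi_1(i)=\psi_2(j)\}\subseteq V_1\times V_2$. Let $I_=(M)$ be the sum of $\prod_{F_1}x_{\psi_1(e)}\prod_{F_2}x_{\psi_2(e)}$ over the pairs whose matching equals $M$. Let $I_\supseteq(M)$ be the sum over the pairs whose matching contains $M$. Inclusion--exclusion and Cauchy--Schwarz give
\begin{equation}\label{ie}
I_=(M)=\sum_{M'\supseteq M}(-1)^{|M'\setminus M|}I_\supseteq(M'),\qquad|I_\supseteq(M')|\le\|R_{F_1,U_1}\|\,\|R_{F_2,U_2}\|,
\end{equation}
where $M'$ ranges over matchings and $U_1,U_2$ are the sets it covers.

\begin{lemma}\label{rooted}
Let $F$ have $v$ vertices, and let $U$ contain all its isolated vertices. Then $\|R_{F,U}\|^2=O(N^v)$. If $U$ also contains a non-isolated vertex, then $\|R_{F,U}\|^2=o(N^v)$.
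\end{lemma}

\begin{proof}
We use induction on $|V\setminus U|$. Write $u=|U|$.

\emph{Case 1: no edge meets both $U$ and $V\setminus U$.} This includes the base case $U=V$. Let $F'$ be the diagram induced on $V\setminus U$. Inclusion--exclusion on the constraint that the copy of $F'$ avoids $\phi(U)$ gives
\[R_{F,U}(\phi)=\prod_{e\subseteq U}x_{\phi(e)}\cdot\sum_M(-1)^{|M|}R_{F',W}(\phi\circ M).\]
Here $M$ ranges over injections from subsets $W$ of $V\setminus U$ into $U$, and $|M|=|W|$. By induction, a term with $W\ne\emptyset$ has squared norm $O(N^{u-|W|})\cdot O(N^{v-u})=o(N^v)$. The term with $W=\emptyset$ has squared norm
\[I(F')^2\sum_\phi\prod_{e\subseteq U}x_{\phi(e)}^2=O(N^{v-u})\sum_\phi\prod_{e\subseteq U}x_{\phi(e)}^2.\]
The last sum is $O(N^u)$. If $U$ contains a non-isolated vertex, then it contains an edge, and the sum is $o(N^u)$ by \eqref{standing}.

\emph{Case 2: some edge meets both $U$ and $V\setminus U$.} Delete the edges inside $U$ to obtain a hypergraph $F^\circ$ on $V$. Its isolated vertices lie in $U$, and their number $u_0$ is smaller than $u$. As $x$ is bounded, it suffices to bound $\|R_{F^\circ,U}\|^2=I_\supseteq(M_0)$, where $F_1=F_2=F^\circ$ and $M_0$ is the identity matching on $U$.

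Gluing two copies of $F^\circ$ along $U$ creates no doubled edge. It yields a diagram on $2v-u-u_0$ vertices together with $u_0$ isolated vertices. Hence
\[I_=(M_0)=O\big(N^{u_0+(2v-u-u_0)/2}\big)=o(N^v).\]
For $M'\supsetneq M_0$, the induction hypothesis and the inequality in \eqref{ie} give $I_\supseteq(M')=o(N^v)$. The identity in \eqref{ie} now gives $I_\supseteq(M_0)=o(N^v)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{factor} in (B)]
Lemma~\ref{rooted} and \eqref{ie} with $M=\emptyset$ give \eqref{mult}.

Let $H\in\HH$. Bounding each term of $I(H)$ shows that $m_H(X)^2=O(\omega(H))$, so $\nu_H>0$. Let $F$ be a nonempty proper subhypergraph of $H$, with vertex set $U$.

If $U=V(H)$, then $\omega(F)\ge\omega(H)/p$. This diverges, because either $\nu_H=\infty$ or $p\to0$. Otherwise, let $H^\circ$ be $H$ without the edges inside $U$. Since $H$ is connected, $U$ contains a non-isolated vertex of $H^\circ$. By Cauchy--Schwarz and Lemma~\ref{rooted},
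\[I(H)^2\le\Big(\sum_\phi\prod_{e\in H,\,e\subseteq U}x_{\phi(e)}^2\Big)\,\|R_{H^\circ,U}\|^2=O(\omega(F))\cdot o(N^{v(H)}).\]
Thus $m_H(X)^2=o(\omega(F))$, and $\omega(F)\to\infty$.
\end{proof}

\section{The counts under the null}

We need the joint limit of the $T_G$ whose components are admissible. Limits of this type are classical \citep{Janson94}; we give a proof that covers all densities at once. For $\theta\in\mathbb C$ and $\nu=\nu_H$, put
\[\Lambda_H(\theta)=e^{\theta\xi_H-\theta^2/2}\quad(\nu=\infty),\qquad
\Lambda_H(\theta)=(1+\theta/\sqrt\nu)^{\nu+\sqrt\nu\,\xi_H}e^{-\theta\sqrt\nu}\quad(\nu<\infty).\]
Then $\E\Lambda_H(\theta)=1$ and $\Lambda_H(\theta)=\sum_j\theta^jC_{H,j}(\xi_H)/j!$, where $C_{H,j}$ is a Hermite or Charlier polynomial and $C_{H,1}(z)=z$. A direct computation gives
\begin{equation}\label{gen}
\E\prod_i\Lambda_H(\theta_i)=\exp\Big(\sum_{|J|\ge2}\nu^{1-|J|/2}\prod_{i\in J}\theta_i\Big),
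\end{equation}
where for $\nu=\infty$ only the terms with $|J|=2$ are present.

\begin{lemma}\label{null}
Under $\P_0$, jointly over all diagrams $G$ with admissible components,
\begin{equation}\label{nulllimit}
T_G\rightsquigarrow\prod_H\frac{C_{H,j_H(G)}(\xi_H)}{\sqrt{j_H(G)!}}.
\end{equation}
\end{lemma}

\begin{proof}
We show that all joint moments converge. This suffices. Gaussian and Poisson laws are determined by their moments, so $(T_H)\rightsquigarrow(\xi_H)$. Expanding a square then shows that $T_G$ differs by $o(1)$ in $L^2$ from the polynomial in \eqref{nulllimit} evaluated at $(T_H)$.

Let $H_1,\dots,H_b$ list the components of $G_1,\dots,G_k$. Up to a factor $1+o(1)$,
\[\E_0\prod_i\Big(T_{G_i}\prod_H\sqrt{j_H(G_i)!}\Big)=\prod_cn_{H_c}^{-1/2}\sum_{\alpha_1,\dots,\alpha_b}\E_0\prod_c\prod_{e\in\alpha_c}h_{a(e)}(Y_e).\]
Here $\alpha_c$ is a copy of $H_c$, and copies that come from the same $G_i$ are vertex-disjoint. A term vanishes unless every edge of the union, and hence every vertex, lies in at least two copies. An edge lying in $j\ge2$ copies contributes $O(p^{1-j/2})$. A given intersection pattern therefore contributes at most a constant times
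\[\omega\Big(\bigcup_c\alpha_c\Big)\prod_c\omega(\alpha_c)^{-1/2}=\prod_c\omega(J_c)^{-1/2},\qquad
J_c=\alpha_c\cap\bigcup_{c'<c}\alpha_{c'}\cap\bigcup_{c'>c}\alpha_{c'}.\]
The equality holds because a vertex or edge that lies in $j$ copies lies in exactly $j-2$ of the $J_c$. It is valid for every ordering of the copies. By admissibility, the pattern is negligible unless, in every ordering, each $J_c$ either is empty or equals $\alpha_c$ with $\nu_{H_c}<\infty$.

Consider a pattern that is not negligible. Suppose that a vertex lies in three copies $\alpha,\beta,\gamma$. Placing $\alpha$ first and $\beta$ second shows that $\beta\subseteq\alpha$ and that $\beta$ has finite $\nu$. By symmetry the three copies coincide. All their vertices are then covered three times, so any copy that meets them coincides with them.

Every other copy $\alpha$ has all its vertices covered exactly twice. Each of its edges lies in exactly one other copy, and edges that share a vertex have the same partner. By connectivity, $\alpha$ is contained in a single partner $\beta$, and likewise $\beta\subseteq\alpha$. Their labels must agree, by orthogonality.

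The copies thus fall into vertex-disjoint blocks of identical copies. A block of two copies contributes $1$. A block of $j\ge3$ copies of $H$ contributes $n_H^{1-j/2}(\E_0h_1^j)^{e(H)}\to\nu_H^{1-j/2}$. The limit is the sum of the products of these weights over all partitions of the components into blocks of at least two isomorphic components, no two from the same $G_i$. Extracting coefficients in \eqref{gen} gives the same sum.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Analytic continuation}

We now know the limit of each term of \eqref{expansion}. We cannot sum these limits in $L^2$, since $\E_0L_\lambda^2$ may diverge. Instead we continue analytically in $\sqrt\lambda$. The use of analytic semigroups to control high-degree terms is in the spirit of \citet{Pisier} and \citet{MN}.

\begin{lemma}\label{continuation}
Let $\Omega\subseteq\mathbb C$ be open and connected, with $0,w\in\Omega$, and let $\epsilon>0$. There are $b_0,\dots,b_D\in\mathbb C$ such that every bounded holomorphic function $f$ from $\Omega$ to a Banach space, with Taylor coefficients $f_k$ at $0$, satisfies
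\[\Big\|f(w)-\sum_{k\le D}b_kf_k\Big\|\le\epsilon\sup_\Omega\|f\|.\]
\end{lemma}

\begin{proof}
By duality we may take $f$ scalar. Montel's theorem and the identity theorem give a $D$ such that $|f(w)|\le\epsilon\sup|f|$ on the subspace $\{f_0=\dots=f_D=0\}$. By Hahn--Banach, extend $f\mapsto f(w)$ from this subspace to a functional of norm at most $\epsilon$. Its difference from $f\mapsto f(w)$ vanishes on the subspace, so it is a linear combination of $f_0,\dots,f_D$.
\end{proof}

The next proposition allows a random signal, for which \eqref{expansion} holds with coefficients $\E\,m_G(X)$.

\begin{proposition}\label{identify}
Suppose that $X$ has bounded support for each $N$, that $\E\,m_G(X)$ has the limit \eqref{product} for every $G$, and that every $H\in\HH$ is admissible. Suppose also that $\E_0L_{\lambda_1}^q=O(1)$ for some $q\in(1,2)$. Then for $\lambda<\lambda_1$, the product $\Lambda=\prod_{H\in\HH}\Lambda_H(\theta_H)$ converges almost surely and in $L^q$. It is almost surely positive, all $\delta_H$ exceed $-1$, and under $\P_0$,
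\begin{equation}\label{joint}
\big(L_\lambda,(T_H)_{H\in\HH}\big)\rightsquigarrow\big(\Lambda,(\xi_H)_{H\in\HH}\big).
\end{equation}
\end{proposition}

\begin{proof}
Consider the entire $L^q(\P_0)$-valued function
\[F_N(w)=\sum_kw^kF_{N,k},\qquad F_{N,k}=\lambda_1^{k/2}\sum_{|G|=k}\E\,m_G(X)\,T_G.\]
For $w\in[0,1]$ it equals $U_wL_{\lambda_1}=L_{w^2\lambda_1}$. By (F3), it is bounded uniformly in $N$ on the disc $|w|<1/(2C_q)$. By (F2) and the identity theorem, it is also uniformly bounded on the image of a sector under $z\mapsto e^{-z}$. The union $\Omega$ of these two sets is open and connected, contains $[0,1)$, and does not depend on $N$.

\emph{Step 1: the Taylor coefficients.} A diagram with a component outside $\HH$ contributes $o(1)$ in $L^2$ to $F_{N,k}$. By Lemma~\ref{null}, the $F_{N,k}$ converge in law, jointly with $(T_H)$, to
\[F_k=[w^k]\prod_{H\in\HH}\Lambda_H\big(w^{|H|}\lambda_1^{|H|/2}m_H\big).\]
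Each $F_k$ is a polynomial in finitely many $\xi_H$. Each $F_{N,k}$ is bounded in $L^2$, so the $L^q$ norms of finite linear combinations also converge.

\emph{Step 2: the limit is a function of $\xi$.} Fix $w\in[0,1)$. By Lemma~\ref{continuation}, $F_N(w)$ is within $O(\epsilon)$ in $L^q$ of $\sum_kb_kF_{N,k}$, uniformly in $N$. By Step 1, the variables $\sum_kb_kF_k$ are therefore Cauchy in $L^q$ as $\epsilon\to0$. Their limit $F(w)$ is measurable with respect to $(\xi_H)$, and
\[\big(F_N(w),(T_H)\big)\rightsquigarrow\big(F(w),(\xi_H)\big).\]
In particular $F(w)\ge0$.

\emph{Step 3: identification.} Let $\mathcal F_D=\sigma(\xi_H:H\in\HH,\,|H|\le D)$, and let $\Lambda^D(w)$ be the product in Step 1 restricted to $|H|\le D$. Let $\varphi$ be a bounded continuous function of the corresponding coordinates. The functions $f_N(w)=\E_0[F_N(w)\varphi(T)]$ are holomorphic and uniformly bounded on $\Omega$. Their Taylor coefficients at $0$ converge to $\E[F_k\varphi(\xi)]$. These are the coefficients of the entire function $\E[\Lambda^D(w)\varphi(\xi)]$, because the omitted factors are independent of $\mathcal F_D$ and have mean one.

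By Vitali's theorem, $f_N$ converges to that function throughout $\Omega$. For $w\in[0,1)$, Step 2 and uniform integrability also give $f_N(w)\to\E[F(w)\varphi(\xi)]$. Hence
\[\E[F(w)\mid\mathcal F_D]=\Lambda^D(w).\]
By martingale convergence, $\Lambda^D(w)\to F(w)$ almost surely and in $L^q$. Taking $w=\sqrt{\lambda/\lambda_1}$ proves \eqref{joint}.

\emph{Step 4: positivity.} Each factor $\Lambda_H(\theta_H)=\E[\Lambda\mid\xi_H]$ is non-negative, so $\delta_H\ge-1$. This holds for every $\lambda<\lambda_1$, and $\delta_H$ is proportional to $\lambda^{|H|/2}$, so the inequality is strict. All factors are therefore positive, and $\{\Lambda>0\}$ is a tail event. Since $\E\Lambda=1$, it has probability one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\lambda_1\in(\lambda,\lambda_0)$. Lemma~\ref{apriori} and Proposition~\ref{factor} verify the hypotheses of Proposition~\ref{identify}. Note that $\log\Lambda_H(\theta_H)=\ell_H(\xi_H)$. Since $\Lambda>0$, \eqref{joint} gives (i) under $\P_0$ and the limit law in (ii). As also $\E\Lambda=1$, Le Cam's first lemma gives mutual contiguity, which transfers (i) to $\P_\lambda$. The $L^q$ bound makes $L_\lambda\log L_\lambda$ uniformly integrable. Together with the $L^q$ convergence of the product, this gives
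\[\E_0[L_\lambda\log L_\lambda]\to\E[\Lambda\log\Lambda]=\sum_{H\in\HH}\E\big[\Lambda_H(\theta_H)\,\ell_H(\xi_H)\big],\]
which is (iii).
\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Corollary~\ref{clt}]
We first check that $\nu_H=\infty$ for all $H\in\HH$. This is clear in (G). In (B) with $r=2$, view $X$ as a matrix with zero diagonal. The bound $m_{C_4}(X)=O(1)$ for the $4$-cycle gives
\[\tr(X/N)^4=O\big((Np)^{-2}+N^{-1}\big),\]
so $\|X\|_{\mathrm{op}}=o(N)$. Summing first over the two ends of one edge of $H$ shows that $\sum_\psi\prod_{e\in H}X_{\psi(e)}=o(N^{v(H)})$. Thus $m_H(X)^2=o(\omega(H))$, and $m_H\ne0$ forces $\nu_H=\infty$.

Theorem~\ref{main} now gives the finiteness of $\sigma^2$, the null limit and the divergence. Le Cam's third lemma gives the limit under $\P_\lambda$, and $\err^*(\lambda)\to\E\min(\Lambda,1)=\mathsf{erfc}(\sigma/\sqrt8)$.

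In (G), Parseval's identity gives
\[\E\exp\Big(\lambda\sum_eX_eX_{\tau(e)}\Big)=\E_0L_\lambda^2=\sum_G\lambda^{|G|}m_G(X)^2.\]
By \eqref{product}, this power series converges coefficientwise to $\exp(\sum_H\lambda^{|H|}m_H^2)$. Taking formal logarithms proves \eqref{cumulants}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{efficient}]
Replacing $X$ by $\sqrt{\lambda_0}X$, we may assume $\lambda_0=1$. If the claim fails, there are models of increasing sizes such that, in the $D$-th one, no test of degree $D$ of the stated form is within $\epsilon$ of optimal. Pass to a convergent subsequence and apply Theorem~\ref{main}.

The excess error of the test $\{S_{D_0}>0\}$ is the $\P_0$-integral of $|L_\lambda-1|$ over the set where it disagrees with $\{L_\lambda>1\}$. This is at most $\E_0\min(|L_\lambda-e^{S_{D_0}}|,\,L_\lambda+1)$. By (i) and uniform integrability, it is eventually below $\epsilon$ for some fixed $D_0$. This is a contradiction.
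\end{proof}

\begin{proof}[Proof of Theorem~\ref{random}]
Fix $\eta\in(0,1/8)$. By contiguity there is $K$ such that the invariant event $A=\{L_{\lambda_0}\le K\}$ has $\P_{\lambda_0}(A)\ge1-\eta$ for large $N$. By Markov's inequality, $\P_{\lambda_0}(A\mid X)\ge1/2$ with probability at least $1-2\eta$.

Tightness, a union bound over $G$ and a diagonal argument now give sets $\mathcal X_N$ of signals, of probability at least $1-4\eta$, with the following properties. Each $X\in\mathcal X_N$ has $\P_{\lambda_0}(A\mid X)\ge1/2$. Moreover, \eqref{standing} and $m_H(X)\to m_H$ hold uniformly over $\mathcal X_N$. Each $\mathcal X_N$ is bounded; in (G) this follows from the bound on $m_G$ for the single edge labelled $2$.

Let $L'_\lambda$ be the likelihood ratio for $X$ conditioned on $\mathcal X_N$. Then $L'_{\lambda_0}\le2K$ on $A$, so Lemma~\ref{moment} bounds $L'_{\lambda_1}$ in some $L^q$ for each $\lambda_1<\lambda_0$. Proposition~\ref{factor} applies to every sequence $X_N\in\mathcal X_N$, so \eqref{product} holds uniformly over $\mathcal X_N$. Hence \eqref{joint} holds for $L'_\lambda$, with a limit that does not depend on $\eta$. Since $\E_0|L_\lambda-L'_\lambda|\le8\eta$, it holds for $L_\lambda$ as well. Statements (i) and (ii) follow as before.
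\end{proof}

\end{document}
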